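\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bzero}{\mathbf{0}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Moments of the Lattice Point Discrepancy]{Power Moments of the Lattice Point Discrepancy of an Arbitrary Oval}
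\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(t)$ be the lattice point discrepancy of the dilate $t\Omega$ of a planar convex body $\Omega$ whose boundary is smooth and positively curved. Tsang and Heath-Brown evaluated higher power moments of $P$ for the disc, but for general $\Omega$ only the mean square had been evaluated. We prove asymptotic formulas for the moments of order up to seven, for every such $\Omega$ and every centre. We also obtain the sharp bound $\int_0^T|P(t)|^p\,dt\ll T^{1+p/2}$ for all $p<22/3$. Both results come from a mean value theorem for exponential sums formed with the support function of $\Omega$.

As an application, we show that Bleher's limit law for $t^{-1/2}P(t)$ has finite moments of all orders below $22/3$. When the centre is a lattice point, its third moment is negative for every $\Omega$.
\end{abstract}

\maketitle

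\section{Introduction}\label{sec intro}

This paper extends the theory of higher power moments in the Gauss circle problem to all smooth, positively curved convex domains in the plane. The known proofs for the disc depend on the arithmetic of square roots of integers. Our argument uses only curvature and positivity, and it needs no Diophantine hypothesis on the domain or on its centre.

By an \emph{oval} we mean a compact convex set $\Omega\subset\R^2$ which contains the origin in its interior and whose boundary is a $C^\infty$ curve of everywhere positive curvature. For $t>0$ and $\bal\in\R^2$, put
\[
N(t,\bal):=\#\big(\Z^2\cap(t\Omega+\bal)\big),\qquad P(t,\bal):=N(t,\bal)-|\Omega|t^2,\qquad F(t,\bal):=\frac{P(t,\bal)}{t^{1/2}},
\]
where $|\Omega|$ is the area of $\Omega$. Counting the unit squares that meet the boundary gives
\begin{equation}\label{eq trivial}
P(t,\bal)\ll 1+t .
\end{equation}
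The extension of Hardy's conjecture to ovals predicts that
\begin{equation}\label{eq hardy}
P(t,\bal)\ll_\eps t^{1/2+\eps}\qquad(t\ge1).
\end{equation}
Van der Corput obtained the exponent $2/3$, and Huxley \cite{Hux03} lowered it to $131/208+\eps$. See \cite{IKKN} for the history and \cite{CGZZ} for recent work on the disc.

Much of the evidence for \eqref{eq hardy} comes from averages over $t$. Nowak \cite{Now} proved that $\int_0^TP(t,\bzero)^2\,dt\ll T^2$ for every oval. Bleher then described the statistics of $F$.

\begin{theorem}[Bleher \cite{Ble}]\label{thm bleher}
For every oval $\Omega$ and every $\bal\in\R^2$ there is a probability measure $\nu_{\bal}$ on $\R$ such that
\[
\lim_{T\to\infty}\frac1T\int_1^T\Phi\big(F(t,\bal)\big)\,dt=\int_\R\Phi\,d\nu_{\bal}
\]
for all bounded continuous $\Phi$. The same holds for $\Phi(x)=x^2$, and this limit is finite.
\end{theorem}

Mean square bounds were later proved over short intervals and for rough boundaries \cite{Hux95,ISS}. For the disc centred at the origin one knows considerably more. Tsang \cite{Tsa} evaluated the third and fourth moments, and Heath-Brown \cite{HB92} evaluated all moments up to the ninth. In that case the frequencies of $F$ are the numbers $\sqrt n$, whose spacing is easy to control. For a general oval the frequencies are the values of the support function at lattice points, and these have no comparable structure. This leaves the following problem.

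\begin{problem}\label{prob}
Do the theorems of Tsang and Heath-Brown extend to every oval? That is, for $j=3,4,\dots$, does $\int_0^T|P(t,\bal)|^j\,dt$ have order at most $T^{1+j/2}$, and does the $j$-th moment of $F$ converge to that of $\nu_{\bal}$?
\end{problem}

As far as we know, this was open for every $j\ge3$; compare \S1.3 and \S3.1 of the survey \cite{IKKN}. The existing higher moment bounds for general ovals involve an average over the centre. Huxley \cite{Hux14} bounded $F(t,\cdot)$ in $L^4([0,1]^2)$ up to a logarithm. Colzani, Gariboldi and Gigante \cite{CGG} proved that
\[
\int_T^{T+1}\int_{[0,1]^2}|F(t,\bal)|^p\,d\bal\,dt\ll1\qquad\text{for } p<4+\tfrac{10}{11}.
\]
These results need little or no averaging in $t$, but they say nothing about a prescribed centre.

We answer Problem \ref{prob} affirmatively for $3\le j\le7$. Our method does not reach $j=8$ or $j=9$.

\subsection{Main Results}

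Throughout, $\Omega$ is a fixed oval. Our principal result bounds the frequency of large values of $F$, with no loss in $T$.

\begin{theorem}[Main Theorem]\label{thm main}
For every $\eps>0$, all $T,V\ge1$ and all $\bal\in\R^2$,
\[
\meas\big\{t\in[1,T]:|P(t,\bal)|>Vt^{1/2}\big\}\ll T\,V^{-\frac{22}3+\eps}.
\]
The implied constant depends only on $\Omega$ and $\eps$.
\end{theorem}

Integrating against $pV^{p-1}\,dV$ gives an $L^p$ form of \eqref{eq hardy}.

\begin{corollary}\label{cor Lp}
Let $0<p<22/3$. Then, uniformly for $T\ge1$ and $\bal\in\R^2$,
\[
\frac1T\int_1^T|F(t,\bal)|^p\,dt\ll_p1\qquad\text{and}\qquad\int_0^T|P(t,\bal)|^p\,dt\ll_pT^{1+\frac p2}.
\]
\end{corollary}

To state the asymptotic formulas, we introduce the support function
\[
h(\bxi):=\max_{\bx\in\Omega}\bx\cdot\bxi .
\]
For $\bxi\ne\bzero$, let $\varrho(\bxi)$ be the radius of curvature of $\partial\Omega$ at the point with outer normal $\bxi/|\bxi|$, and put $c(\bxi):=\varrho(\bxi)^{1/2}|\bxi|^{-3/2}$. For an integer $j\ge1$ define
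\begin{equation}\label{def Mj}
M_j(\bal):=\frac1{(2\pi)^j}\sum c(\bk_1)\cdots c(\bk_j)\cos\Big(\sum_{i=1}^j\sigma_i\Big(2\pi\bk_i\cdot\bal-\frac{3\pi}4\Big)\Big).
\end{equation}
Here the outer sum runs over all $\sigma_1,\dots,\sigma_j\in\{\pm1\}$ and $\bk_1,\dots,\bk_j\in\Z^2\setminus\{\bzero\}$ such that $\sigma_1h(\bk_1)+\dots+\sigma_jh(\bk_j)=0$.

\begin{theorem}\label{thm moments}
Let $\bal\in\R^2$, and let $T\to\infty$.
\begin{itemize}
\item[(i)] For $0<p<22/3$, the integral $\int|x|^p\,d\nu_{\bal}(x)$ is finite and
\[
\int_0^T|P(t,\bal)|^p\,dt=\Big(\frac2{p+2}\int_\R|x|^p\,d\nu_{\bal}(x)+o(1)\Big)T^{1+\frac p2}.
\]
\item[(ii)] For $1\le j\le7$, the series \eqref{def Mj} converges absolutely, its sum equals $\int x^j\,d\nu_{\bal}(x)$, and
\[
\int_0^TP(t,\bal)^j\,dt=\Big(\frac2{j+2}M_j(\bal)+o(1)\Big)T^{1+\frac j2}.
\]
\end{itemize}
\end{theorem}

Both theorems rest on a mean value estimate, which takes the place of the arithmetic of square roots. For an integer $s\ge0$ and real $K,D\ge1$, let
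\[
\fM_s(K,D):=\sup_{|a_\bk|\le1}\ \frac1D\int_0^D\Big|\sum_{0<|\bk|\le K}a_\bk\,e\big(th(\bk)\big)\Big|^{2s}dt ,
\]
where $e(x):=e^{2\pi ix}$ and $\fM_0:=1$. We also set
\begin{equation}\label{def theta}
\theta_s:=3-2^{2-s},\qquad\text{so that}\qquad(\theta_0,\theta_1,\theta_2,\theta_3,\theta_4)=\big(-1,\,1,\,2,\,\tfrac52,\,\tfrac{11}4\big).
\end{equation}

\begin{theorem}\label{thm mean}
For every integer $s\ge1$, every $\eps>0$ and all $K,D\ge1$,
\[
\fM_s(K,D)\ll_{s,\eps}K^{4s-1+\eps}\big(D^{-1}+K^{-\theta_s}\big).
\]
\end{theorem}

\subsection{Applications to the limit law and to spacing problems}

Tsang's third moment formula shows that the error term in the circle problem is skewed towards negative values. The same is true of every oval.

\begin{corollary}\label{cor skew}
We have $\nu_{\bal}(\{|x|>V\})\ll_\eps V^{-22/3+\eps}$ for $V\ge1$, uniformly in $\bal$. Moreover,
\[
\int_\R x^3\,d\nu_{\bzero}(x)=-\frac{3\sqrt2}{8\pi^3}\sum_{h(\bk_1)+h(\bk_2)=h(\bk_3)}c(\bk_1)c(\bk_2)c(\bk_3)<0 .
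\]
In particular, $\nu_{\bzero}$ is never symmetric about the origin.
\end{corollary}

\begin{proof}
The tail bound follows from Theorems \ref{thm bleher} and \ref{thm main}. Now take $j=3$ and $\bal=\bzero$ in \eqref{def Mj}. Since $h>0$, only the six sign patterns with $\sigma_1+\sigma_2+\sigma_3=\pm1$ occur, and for each of them the cosine equals $-1/\sqrt2$. The sum is not empty, because it contains the triples $(\bk,\bk,2\bk)$.
\end{proof}

Theorem \ref{thm mean} also gives an analogue, for support functions, of the spacing theorem of Robert and Sargos \cite{RS}.

\begin{corollary}\label{cor spacing}
Let $s\ge1$, $K\ge1$ and $0<\Delta\le1/2$. The number of tuples $(\bk_1,\dots,\bk_{2s})$ of lattice points with $0<|\bk_i|\le K$ and
\[
\big|h(\bk_1)+\dots+h(\bk_s)-h(\bk_{s+1})-\dots-h(\bk_{2s})\big|\le\Delta
\]
is $O_{s,\eps}\big(K^{4s-1+\eps}(\Delta+K^{-\theta_s})\big)$.
\end{corollary}

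\begin{proof}
Put $D=1/(2\Delta)$. The Fourier transform of $\max(0,1-|t|/D)$ is non-negative, and it is at least $4D/\pi^2$ on $[-\Delta,\Delta]$. Integrating $|\sum_{0<|\bk|\le K}e(th(\bk))|^{2s}$ against this weight shows that the number of tuples is $O(\fM_s(K,D))$.
\end{proof}

\subsection{Novelties and comparison with previous work}

The proof of Theorem \ref{thm mean} is a bootstrap. Poisson summation turns one counting problem into a dual one. Positivity allows the dual problem to be enlarged, and a second Poisson summation returns to the first problem at a smaller scale.

This scheme is not ours. Versions of it appear in the work of Heath-Brown \cite{HB95} and of Robert and Sargos \cite{RS}. Huang \cite{Hua} developed it for rational points near curved hypersurfaces. The case $s=1$ of Theorem \ref{thm mean} can be deduced from his theorem, and on its own it would give Corollary \ref{cor Lp} for $p<4$. Srivastava \cite{Sri}, following Schindler and Yamagishi \cite{SY}, iterated between a manifold of higher codimension and a dual family of hypersurfaces. Our two problems are related in the same way. One counts $2s$-tuples of lattice points in a common thin annulus, and the other counts the tuples in Corollary \ref{cor spacing}.

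In its usual form, the scheme produces the two main terms $K^{4s-1}/D$ and $(KD)^s$. They balance at $D=K^{(3s-1)/(s+1)}$, which is smaller than $K^{\theta_s}$ for every $s\ge2$. We add two ingredients.

\begin{itemize}
\item We enlarge only those annuli that contain many more lattice points than expected. The remaining annuli give a pointwise bound for the exponential sum. We apply that bound to just two of the $2s$ factors and estimate the other factors by the moment of order $2s-2$. This couples the induction on scales to an induction on $s$, and it yields the recursion $2\theta_s=3+\theta_{s-1}$. Separating a positive function according to whether it exceeds its expected size is familiar from the high--low method \cite{GSW}.
\item In passing from exponential sums to $P$, we smooth at a scale that depends on the level $V$. Different moments are then used in different frequency ranges. As a result the $\eps$-loss in Theorem \ref{thm mean} falls on $V$ and not on $T$, which is what the asymptotic formulas require.
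\end{itemize}

\subsection{Sharpness}

Since $M_2(\bzero)>0$, the constant in Theorem \ref{thm moments}(i) is positive for $\bal=\bzero$. Thus the order of magnitude in Corollary \ref{cor Lp} is exact. By the Cauchy--Schwarz inequality, the count in Corollary \ref{cor spacing} is $\gg\Delta K^{4s-1}$. Hence that corollary is sharp up to $K^\eps$ when $\Delta\ge K^{-\theta_s}$, and so is Theorem \ref{thm mean} when $D\le K^{\theta_s}$.

We do not expect the exponent $22/3$ to be optimal. It arises as follows. The frequencies $|\bk|\asymp K$ contribute $O(K^{-1/2+\eps})$ to the sixth moment of $F$ and $O(K^{1/4+\eps})$ to the eighth, and the interpolated exponent vanishes at $p=22/3$. Since $N(t,\bal)$ increases with $t$, a large value $|F(T,\bal)|=V$ persists on an interval of length $\gg VT^{-1/2}$. Theorem \ref{thm main} with an exponent $p$ in place of $22/3$ would therefore imply
\[
P(t,\bal)\ll t^{\frac12+\frac3{2p+2}+\eps}.
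\]
So $p=8$ corresponds to van der Corput's exponent $2/3$, and a positive answer to Problem \ref{prob} for all $j$ would prove \eqref{eq hardy}.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec prelim} contains the standard tools that we need.
\item Section \ref{sec overview} derives Theorem \ref{thm mean} from a self-improving estimate, Proposition \ref{prop improve}. That estimate is reduced to Propositions \ref{prop sums to annuli} and \ref{prop annuli to sums}, which are proved in Sections \ref{sec sums to annuli} and \ref{sec annuli to sums}.
\item Sections \ref{sec main} and \ref{sec moments} contain the proofs of Theorems \ref{thm main} and \ref{thm moments}.
\end{itemize}

\subsection{Notation}
Vectors are written in boldface, $|\cdot|$ is the Euclidean norm, and $\bk,\bn$ range over $\Z^2$. The Fourier transform is $\widehat f(\bxi)=\int f(\bx)e(-\bx\cdot\bxi)\,d\bx$. The gauge function of $\Omega$ is
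\[
g(\bx):=\inf\{t>0:\bx\in t\Omega\}.
\]
Both $g$ and $h$ are homogeneous of degree one and comparable to $|\cdot|$. Implied constants may depend on $\Omega$, on the fixed cut-offs $\phi$ and $w$ chosen below, and on exponents such as $s,p,\beta,\gamma,\eta,\eps$. They never depend on $\bal$ or on the size parameters. Finally,
\[
\|f\|_{p,X}:=\Big(\frac1X\int_0^X|f(t)|^p\,dt\Big)^{1/p}.
\]

\section{Preliminaries}\label{sec prelim}

\subsection{Stationary Phase Expansions}

We quote two classical results.

\begin{lemma}\label{lem hlawka}
For $\bxi\ne\bzero$, the indicator function of $\Omega$ satisfies
\[
\widehat{1_\Omega}(\bxi)=\frac1{2\pi}\Big(c(\bxi)\,e\big(-h(\bxi)+\tfrac38\big)+c(-\bxi)\,e\big(h(-\bxi)-\tfrac38\big)\Big)+O\big(|\bxi|^{-5/2}\big).
\]
\end{lemma}

\begin{proof}
This is due to Hlawka and Herz; see \cite{Her} or \cite[Corollary 7.7.15]{Hor}.
\end{proof}

The polar body $\Omega^*:=\{\bxi:h(\bxi)\le1\}$ is again an oval, and its support function is $g$ (see \cite[\S\S1.7, 2.5]{Sch}). If we write $\bxi=r\boldsymbol{\omega}$ with $r=h(\bxi)$ and $\boldsymbol{\omega}\in\partial\Omega^*$, then $d\bxi=r\,dr\,d\tau(\boldsymbol{\omega})$. Here $\tau$ is a smooth multiple of arc length on $\partial\Omega^*$.

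\begin{lemma}\label{lem curve}
For $\bx\ne\bzero$ we have
\[
\widehat\tau(\bx)=b_+(\bx)\,e(-g(\bx))+b_-(\bx)\,e(g(-\bx)),
\]
where $b_\pm$ are smooth and their derivatives of order $\ell$ are $O_\ell(|\bx|^{-1/2-\ell})$ for every $\ell\ge0$.
\end{lemma}

\begin{proof}
See \cite[Theorem 1.2.1]{Sog}.
\end{proof}

\subsection{The Smoothed Discrepancy}

Fix an even function $\phi\in C_0^\infty(\R^2)$ supported in $\Omega\cap(-\Omega)$, with $\phi\ge0$ and $\int\phi=1$. For $0<\delta\le1$ and $t\in\R$, define
\begin{equation}\label{def Fdelta}
F_\delta(t,\bal):=\frac1\pi\sum_{\bk\ne\bzero}c(\bk)\,\widehat\phi(\delta\bk)\cos\Big(2\pi th(\bk)+2\pi\bk\cdot\bal-\frac{3\pi}4\Big).
\end{equation}
The rapid decay of $\widehat\phi$ gives
\begin{equation}\label{eq sup}
F_\delta(t,\bal)\ll\delta^{-1/2}.
\end{equation}

\begin{lemma}\label{lem sandwich}
There is a constant $C_1$ such that, for $t\ge2$, $0<\delta\le1$ and $\bal\in\R^2$,
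\[
F_\delta(t-\delta,\bal)-C_1\big(\delta t^{1/2}+t^{-1}\big)\le F(t,\bal)\le F_\delta(t+\delta,\bal)+C_1\big(\delta t^{1/2}+t^{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $\phi_\delta:=\delta^{-2}\phi(\cdot/\delta)$. By convexity, $u\Omega+\delta\Omega=(u+\delta)\Omega$ for $u>0$. Therefore
\begin{equation}\label{eq sandwich}
1_{(t-\delta)\Omega}*\phi_\delta\le1_{t\Omega}\le1_{(t+\delta)\Omega}*\phi_\delta .
\end{equation}
For $u\ge1$, Poisson summation and Lemma \ref{lem hlawka} give
\begin{align*}
\sum_{\bn}(1_{u\Omega}*\phi_\delta)(\bn-\bal)&=u^2\sum_{\bk}\widehat{1_\Omega}(u\bk)\,\widehat\phi(\delta\bk)\,e(-\bk\cdot\bal)\\
&=|\Omega|u^2+u^{1/2}F_\delta(u,\bal)+O(u^{-1/2}).
\end{align*}
Take $u=t\pm\delta$. Then $u^2=t^2+O(\delta t)$. By \eqref{eq sup}, replacing the factor $u^{1/2}$ by $t^{1/2}$ costs $O(t^{-1/2})$. The lemma now follows from \eqref{eq sandwich}.
\end{proof}

\subsection{The Majorant Principle}

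The next inequality is well known; compare \cite[Chapter 7]{Mon}.

\begin{lemma}\label{lem majorant}
Let $A(t)=\sum a_ie(\lambda_it)$ and $B(t)=\sum b_ie(\lambda_it)$ be finite sums with $\lambda_i\in\R$ and $|a_i|\le b_i$. Then, for every integer $s\ge1$ and every interval $I$ of length $D$,
\[
\int_I|A(t)|^{2s}\,dt\le4\int_0^D|B(t)|^{2s}\,dt .
\]
\end{lemma}

\begin{proof}
Let $t_0$ be the midpoint of $I$. The function $\psi(t):=\max(0,1-|t|/D)$ has non-negative Fourier transform, and $\psi\ge1/2$ on $[-D/2,D/2]$. Expanding the powers and comparing term by term, we get
\[
\int_I|A|^{2s}\le2\int_\R\psi(t)|A(t_0+t)|^{2s}\,dt\le2\int_\R\psi(t)|B(t)|^{2s}\,dt .
\]
It remains to note that $|B|$ is even.
\end{proof}

\section{Overview of the Proof of Theorem \ref{thm mean}}\label{sec overview}

For an integer $s\ge0$ and a real number $\beta\ge0$, let $\bH_s(\beta)$ be the assertion that
\[
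\fM_s(K,D)\ll K^{4s-1+\beta}\big(D^{-1}+K^{-\theta_s}\big)\qquad\text{for all }K,D\ge1 .
\]
We shall use the following properties of the exponents \eqref{def theta}, valid for $s\ge1$:
\begin{equation}\label{eq theta}
\theta_{s-1}=2\theta_s-3,\qquad\theta_{s-1}<\theta_s<3,\qquad1\le\theta_s\le s .
\end{equation}
The heart of the argument is that $\bH_s(\beta)$ improves itself.

\begin{proposition}\label{prop improve}
Let $s\ge1$, $\beta,\gamma\ge0$ and $0<\eta<1$. If $\bH_{s-1}(\gamma)$ and $\bH_s(\beta)$ hold, then so does $\bH_s(\tilde\beta)$, where
\[
\tilde\beta:=\max\big(\gamma+2\eta,\ (1-\eta)\beta\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm mean}, assuming Proposition \ref{prop improve}]
We show by induction on $s$ that $\bH_s(\eps)$ holds for every $\eps\in(0,1)$. For $s=0$ this is clear, since $\fM_0=1$ and $\theta_0=-1$.

Let $s\ge1$. As $\theta_s<3$, the trivial bound $\fM_s(K,D)\ll K^{4s}$ gives $\bH_s(4)$. Apply Proposition \ref{prop improve} repeatedly with $\gamma=\eta=\eps/3$. We obtain $\bH_s(\beta_i)$ for the sequence
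\[
\beta_0=4,\qquad\beta_{i+1}=\max\big(\eps,(1-\eps/3)\beta_i\big).
\]
This sequence reaches $\eps$ after a number of steps that depends only on $\eps$.
\end{proof}

Proposition \ref{prop improve} is proved by passing from exponential sums to lattice points in thin annuli and back. We first define the objects on the two sides.

Fix $w\in C_0^\infty((0,\infty))$ with $0\le w\le1$, such that $w(h(\bxi))=1$ whenever $1/2\le|\bxi|\le1$. For $K\ge1$, put
\[
S_K(t):=\sum_{\bk\ne\bzero}w\Big(\frac{h(\bk)}K\Big)e\big(th(\bk)\big).
\]
On the other side, define a positive measure on $[0,\infty)$ by
\[
\mu(I):=\sum_{\substack{\bn\ne\bzero\\ g(\bn)\in I}}g(\bn)^{-1/2}.
\]
For an interval $I$, this is a weighted count of the lattice points in an annulus. If $I$ has length $1/K$ and lies at distance about $D$ from $0$, then the expected size of $\mu(I)$ is $D^{1/2}/K$.

Let $\cI_K$ be the family of intervals $[i/K,(i+1)/K)$ with $i\in\Z_{\ge0}$. Given $D\ge1$ and $\Lambda>0$, call $I\in\cI_K$ \emph{heavy} if $I$ meets $[0,2D]$ and $\mu(I)>\Lambda$. We set
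\[
\fN_s(K,D,\Lambda):=\sum_{I\in\cI_K\text{ heavy}}\mu(I)^{2s}.
\]

The first step bounds a moment of $S_K$ in terms of the previous moment and the heavy intervals.

\begin{proposition}[From exponential sums to annuli]\label{prop sums to annuli}
For $s\ge1$, $K,D\ge1$ and $\Lambda>0$,
\[
\int_0^D|S_K(t)|^{2s}\,dt\ll K^{4s-1}+K^3\Lambda^2\int_0^D|S_K(t)|^{2s-2}\,dt+K^{3s-1}\,\fN_s(K,D,\Lambda).
\]
\end{proposition}

The second step bounds the heavy intervals by exponential sums of a smaller length $L$.

\begin{proposition}[From annuli to exponential sums]\label{prop annuli to sums}
There is a constant $C_0>0$ with the following property. Let $s\ge1$ and $\beta\ge0$, and assume $\bH_s(\beta)$. If $1\le L\le K$, $K/L\in\Z$ and $D\ge L^{\theta_s}$, then
\[
\fN_s\big(K,D,C_0D^{1/2}/L\big)\ll D\,L^{s-\theta_s+\beta}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop improve}, given Propositions \ref{prop sums to annuli} and \ref{prop annuli to sums}]
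For $K\ge1$, choose
\[
D_0:=K^{\theta_s},\qquad L:=K/\lfloor K^\eta\rfloor,\qquad\Lambda:=C_0D_0^{1/2}/L .
\]
Then $1\le L\le K$, $L\asymp K^{1-\eta}$ and $\Lambda^2\ll K^{\theta_s-2+2\eta}$. We apply Proposition \ref{prop sums to annuli} with $D=D_0$ and estimate its last two terms.

The sum $S_K$ has coefficients bounded by $1$ and is supported on $|\bk|\ll K$. Since $\theta_s>\theta_{s-1}$, the hypothesis $\bH_{s-1}(\gamma)$ gives
\[
K^3\Lambda^2\int_0^{D_0}|S_K|^{2s-2}\ll K^3\cdot K^{\theta_s-2+2\eta}\cdot K^{\theta_s}\cdot K^{4s-5-\theta_{s-1}+\gamma}=K^{4s-1+\gamma+2\eta}.
\]
The last equality uses $2\theta_s-\theta_{s-1}=3$. Next, Proposition \ref{prop annuli to sums} and the inequality $s-\theta_s\ge0$ give
\[
K^{3s-1}\fN_s(K,D_0,\Lambda)\ll K^{3s-1+\theta_s}L^{s-\theta_s+\beta}\ll K^{4s-1+(1-\eta)\beta}.
\]
Altogether,
\begin{equation}\label{eq smooth moment}
\int_0^{D_0}|S_K(t)|^{2s}\,dt\ll K^{4s-1+\tilde\beta}.
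\end{equation}

Now let $D\ge1$ and $|a_\bk|\le1$. Cover $[0,D]$ by at most $1+D/D_0$ intervals of length $D_0$. On each of them apply Lemma \ref{lem majorant} with $B=S_K$, followed by \eqref{eq smooth moment}. This yields
\[
\frac1D\int_0^D\Big|\sum_{K/2<|\bk|\le K}a_\bk\,e\big(th(\bk)\big)\Big|^{2s}dt\ll K^{4s-1+\tilde\beta}\big(D^{-1}+K^{-\theta_s}\big).
\]
Finally, use this bound with each $2^{-i}K\ge1$ in place of $K$, and add the results by Minkowski's inequality. Since $4s-1-\theta_s>0$, the terms decay geometrically in $i$. We obtain $\bH_s(\tilde\beta)$.
\end{proof}

\section{Proof of Proposition \ref{prop sums to annuli}}\label{sec sums to annuli}

We start with a pointwise bound.

\begin{lemma}\label{lem pointwise}
For $K\ge1$ and $t\ge0$,
\[
|S_K(t)|\ll\frac{K^2}{(1+Kt)^3}+K^{3/2}\int\frac{d\mu(u)}{(1+K|t-u|)^3}.
\]
\end{lemma}

\begin{proof}
The function $w(h(\bxi)/K)e(th(\bxi))$ is smooth and compactly supported. By Poisson summation, in the polar coordinates introduced before Lemma \ref{lem curve}, we have $S_K(t)=\sum_{\bn}E_{\bn}$ with
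\[
E_{\bn}:=K^2\int_0^\infty r\,w(r)\,e(Ktr)\,\widehat\tau(Kr\bn)\,dr .
\]
Integration by parts gives $E_{\bzero}\ll K^2(1+Kt)^{-3}$.

For $\bn\ne\bzero$ we insert Lemma \ref{lem curve}. The two resulting phases are linear in $r$, with slopes $K(t-g(\bn))$ and $K(t+g(-\bn))$. The amplitudes $r\,w(r)\,b_\pm(Kr\bn)$ are supported in a fixed compact interval. They and their first three derivatives in $r$ are $O((K|\bn|)^{-1/2})$. Hence
\[
E_{\bn}\ll K^{3/2}|\bn|^{-1/2}\Big(\big(1+K|t-g(\bn)|\big)^{-3}+\big(1+K(t+g(-\bn))\big)^{-3}\Big).
\]
Since $|t-g(\bn)|\le t+g(\bn)\ll t+g(-\bn)$, the second term is dominated by the first. As $|\bn|\asymp g(\bn)$, summing over $\bn$ proves the lemma.
\end{proof}

Let $0\le t\le D$. We split the integral in Lemma \ref{lem pointwise} according to the interval $I\in\cI_K$ that contains $u$. Note that
\begin{equation}\label{eq kernel sum}
\sum_{I\in\cI_K}\big(1+K\dist(t,I)\big)^{-3}\ll1 .
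\end{equation}

If $I$ does not meet $[0,2D]$, then $|t-u|\ge u/2$ on $I$. These intervals contribute
\[
\ll K^{3/2}\sum_{g(\bn)>2D}K^{-3}g(\bn)^{-7/2}\ll(KD)^{-3/2}
\]
to the bound for $|S_K(t)|$. By \eqref{eq kernel sum}, the intervals with $\mu(I)\le\Lambda$ contribute $O(K^{3/2}\Lambda)$. The remaining intervals are heavy, and they contribute $O(K^{3/2}H(t))$, where
\[
H(t):=\sum_{I\text{ heavy}}\mu(I)\big(1+K\dist(t,I)\big)^{-3}.
\]
We have shown that
\[
|S_K(t)|\ll K^{3/2}\Lambda+U(t),\qquad U(t):=\frac{K^2}{(1+Kt)^3}+(KD)^{-3/2}+K^{3/2}H(t).
\]

If $U(t)\le K^{3/2}\Lambda$, then $|S_K(t)|^2\ll K^3\Lambda^2$. Otherwise $|S_K(t)|\ll U(t)$. In both cases
\begin{equation}\label{eq dichotomy}
|S_K(t)|^{2s}\ll K^3\Lambda^2|S_K(t)|^{2s-2}+U(t)^{2s}.
\end{equation}
By H\"older's inequality and \eqref{eq kernel sum},
\[
H(t)^{2s}\ll\sum_{I\text{ heavy}}\mu(I)^{2s}\big(1+K\dist(t,I)\big)^{-3},
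\]
and so $\int_\R H^{2s}\ll K^{-1}\fN_s(K,D,\Lambda)$. Since $D(KD)^{-3s}\le1$, it follows that
\[
\int_0^DU(t)^{2s}\,dt\ll K^{4s-1}+K^{3s-1}\fN_s(K,D,\Lambda).
\]
Integrating \eqref{eq dichotomy} over $[0,D]$ completes the proof. \qed

\section{Proof of Proposition \ref{prop annuli to sums}}\label{sec annuli to sums}

In this section $\bal=\bzero$, and we omit it from the notation. Put $\delta:=1/L$ and
\[
G(t):=F_\delta(t+2\delta)-F_\delta(t-2\delta).
\]
The first lemma shows that $G$ detects any excess of $\mu$ over its expected size.

\begin{lemma}\label{lem excess}
There is a constant $C_2$, independent of $L$, such that for all $J\in\cI_L$ and all $t\in J$,
\[
\mu(J)\le C_2\Big(\frac{t^{1/2}}L+\frac1{1+t}+|G(t)|\Big).
\]
\end{lemma}

\begin{proof}
If $t<3$, then $\mu(J)\le\mu([0,4])\ll1$, which suffices. Let $t\ge3$. Since $J\subset(t-\delta,t+\delta]$, we have
\[
\mu(J)\ll t^{-1/2}\big(N(t+\delta)-N(t-\delta)\big).
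\]
Apply the upper bound of Lemma \ref{lem sandwich} at $t+\delta$ and the lower bound at $t-\delta$. This gives
\[
N(t+\delta)-N(t-\delta)\le(t+\delta)^{1/2}F_\delta(t+2\delta)-(t-\delta)^{1/2}F_\delta(t-2\delta)+O\big(\delta t+t^{-1/2}\big).
\]
By \eqref{eq sup}, the right side equals $t^{1/2}G(t)+O(\delta t+t^{-1/2})$.
\end{proof}

The second lemma is where the hypothesis $\bH_s(\beta)$ is used.

\begin{lemma}\label{lem G}
Under the assumptions of Proposition \ref{prop annuli to sums},
\[
\int_0^{3D}|G(t)|^{2s}\,dt\ll D\,L^{s-1-\theta_s+\beta}.
\]
\end{lemma}

\begin{proof}
We have $|e(2\delta h(\bk))-e(-2\delta h(\bk))|\ll|\bk|/L$. So by \eqref{def Fdelta}, $G(t)$ is the real part of a series $\sum_{\bk\ne\bzero}d_\bk\,e(th(\bk))$ with
\[
d_\bk\ll_A|\bk|^{-3/2}\,\frac{|\bk|}L\Big(1+\frac{|\bk|}L\Big)^{-A}\qquad\text{for every }A>0 .
\]
Split the series into the blocks $R/2<|\bk|\le R$ with $R=1,2,4,\dots$. Minkowski's inequality gives
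\[
\|G\|_{2s,3D}\ll\sum_R\frac RL\Big(1+\frac RL\Big)^{-A}\Big(R^{-3s}\,\fM_s(R,3D)\Big)^{\frac1{2s}}.
\]
Since $D\ge L^{\theta_s}$ and $\theta_s<3$, the hypothesis $\bH_s(\beta)$ implies that
\[
R^{-3s}\,\fM_s(R,3D)\ll R^{s-1+\beta}\big(L^{-\theta_s}+R^{-\theta_s}\big)\ll R^{s-1-\theta_s+\beta}\Big(1+\frac RL\Big)^3.
\]
Put $\kappa:=(s-1-\theta_s+\beta)/(2s)$. By \eqref{eq theta} we have $\kappa\ge-1/2$. Taking $A=\kappa+4$, we conclude that
\[
\|G\|_{2s,3D}\ll L^\kappa\sum_R\Big(\frac RL\Big)^{1+\kappa}\Big(1+\frac RL\Big)^{2-A}\ll L^\kappa .
\]
This is the required estimate.
\end{proof}

\subsubsection*{Concluding the proof of Proposition \ref{prop annuli to sums}}
Let $C_0:=4C_2$ and $\Lambda:=C_0D^{1/2}/L$. Since $K/L$ is an integer, each $I\in\cI_K$ lies in exactly one $J\in\cI_L$.

Suppose that $J$ contains a heavy interval. Then $J\subset[0,3D]$ and $\mu(J)>\Lambda$. For $t\in J$ we therefore have $C_2t^{1/2}/L\le\Lambda/2<\mu(J)/2$. The first term in Lemma \ref{lem excess} can thus be absorbed, which leaves
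\[
\mu(J)\le2C_2\Big(\frac1{1+t}+|G(t)|\Big)\qquad\text{for all }t\in J .
\]
Using the positivity of $\mu$, and then averaging over $t\in J$, we get
\[
\sum_{\substack{I\in\cI_K\\ I\subset J}}\mu(I)^{2s}\le\mu(J)^{2s}\ll L\int_J\Big(\frac1{(1+t)^{2s}}+|G(t)|^{2s}\Big)dt .
\]
Now sum over all such $J$ and apply Lemma \ref{lem G}. The result is
\[
\fN_s(K,D,\Lambda)\ll L+D\,L^{s-\theta_s+\beta}.
\]
The second term dominates, because $DL^{s-\theta_s}\ge L^s\ge L$. \qed

\section{Proof of Theorem \ref{thm main}}\label{sec main}

We suppress $\bal$ from the notation; all estimates are uniform in it. For $K=1,2,4,\dots$, let $F_{\delta,K}$ be the part of the series \eqref{def Fdelta} with $K/2<|\bk|\le K$. It is the real part of an exponential sum whose coefficients are $O(K^{-3/2}(1+\delta K)^{-1})$. So for $s\ge1$ and $T\ge1$, Theorem \ref{thm mean} gives
\begin{equation}\label{eq block}
\|F_{\delta,K}\|_{2s,3T}^{2s}\ll(1+\delta K)^{-2}K^{s-1+\eps}\big(T^{-1}+K^{-\theta_s}\big).
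\end{equation}

We may assume that $\eps<1/2$ and that $V$ exceeds a large constant. By \eqref{eq trivial}, bounded values of $t$ then make no contribution. After a dyadic decomposition in $t$, it suffices to prove that
\begin{equation}\label{eq dyadic goal}
\meas\{t\in[T,2T]:|F(t)|>V\}\ll T\,V^{-\frac{22}3+7\eps}\qquad(T\ge2).
\end{equation}
Again by \eqref{eq trivial}, this set is empty unless $V\ll T^{1/2}$. We can therefore choose
\[
\delta:=c_0VT^{-1/2},
\]
with a constant $c_0>0$ so small that $\delta\le1$ and $C_1(\delta t^{1/2}+t^{-1})\le V/2$ on $[T,2T]$. By Lemma \ref{lem sandwich}, if $|F(t)|>V$, then $|F_\delta|>V/2$ at one of the points $t\pm\delta$. Hence the left side of \eqref{eq dyadic goal} is at most
\begin{equation}\label{eq smooth level}
2\meas\{t\in[0,3T]:|F_\delta(t)|>V/2\}.
\end{equation}
With this choice of $\delta$ we have $(1+\delta K)^{-2}T^{-1}\ll(KV)^{-2}$, and \eqref{eq block} becomes
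\begin{equation}\label{eq block V}
\|F_{\delta,K}\|_{2s,3T}^{2s}\ll K^\eps\big(V^{-2}K^{s-3}+K^{s-1-\theta_s}\big).
\end{equation}
Write $F_\delta=\Sigma_1+\Sigma_2+\Sigma_3$, where the three parts collect the blocks with
\[
K\le V^{8/3},\qquad V^{8/3}<K\le V^6,\qquad K>V^6,
\]
respectively. We estimate each part by Minkowski's inequality.

\emph{Low frequencies.} Take $s=4$. For $K\le V^{8/3}$ we have $V^{-2}K\le K^{1/4}$, so the right side of \eqref{eq block V} is $O(K^{1/4+\eps})$. Hence
\[
\|\Sigma_1\|_{8,3T}^8\ll V^{\frac23+3\eps}.
\]

\emph{Intermediate frequencies.} Take $s=3$. The right side of \eqref{eq block V} is
$K^\eps(V^{-2}+K^{-1/2})\ll V^{-4/3+6\eps}$, and there are $O(\log V)$ blocks. Hence
\[
\|\Sigma_2\|_{6,3T}^6\ll V^{-\frac43+7\eps}.
\]

\emph{High frequencies.} Take $s=1$. The right side of \eqref{eq block V} is $O(K^{-1+\eps})$. Hence
\[
\|\Sigma_3\|_{2,3T}^2\ll V^{-6+6\eps}.
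\]

If $|F_\delta(t)|>V/2$, then $|\Sigma_i(t)|>V/6$ for some $i$. By Chebyshev's inequality, \eqref{eq smooth level} is
\[
\ll T\Big(V^{-8+\frac23+3\eps}+V^{-6-\frac43+7\eps}+V^{-2-6+6\eps}\Big)\ll T\,V^{-\frac{22}3+7\eps}.
\]
This proves \eqref{eq dyadic goal}, and hence the theorem. \qed

\section{Proof of Theorem \ref{thm moments}}\label{sec moments}

Fix $\bal$. Let $\Phi(x)=|x|^p$ with $0<p<22/3$, or let $\Phi(x)=x^p$ with $p\in\{1,\dots,7\}$. By Theorem \ref{thm main},
\[
\sup_{T\ge1}\ \frac1T\int_1^T|F(t)|^p\,1_{\{|F(t)|>V\}}\,dt\longrightarrow0\qquad(V\to\infty).
\]
Together with the weak convergence in Theorem \ref{thm bleher}, this uniform integrability shows that $\Phi\in L^1(\nu_{\bal})$ and that
\begin{equation}\label{eq mean Phi}
\frac1T\int_1^T\Phi(F(t))\,dt\longrightarrow\int_\R\Phi\,d\nu_{\bal}.
\end{equation}
Since $\Phi(P(t))=t^{p/2}\Phi(F(t))$, integration by parts yields
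\[
\int_0^T\Phi(P(t))\,dt=\Big(\frac2{p+2}\int_\R\Phi\,d\nu_{\bal}+o(1)\Big)T^{1+\frac p2}.
\]
This proves (i). For (ii), it remains to show that the series \eqref{def Mj} converges absolutely and that it equals the limit in \eqref{eq mean Phi} for $\Phi(x)=x^j$.

We use the seminorms
\[
\|f\|_{B^q}:=\limsup_{T\to\infty}\Big(\frac1T\int_1^T|f(t)|^q\,dt\Big)^{1/q},
\]
which increase with $q$. Let $Y$ run through the powers of $2$, and put
\begin{align*}
F^Y(t)&:=\frac1\pi\sum_{0<|\bk|\le Y}c(\bk)\cos\Big(2\pi th(\bk)+2\pi\bk\cdot\bal-\frac{3\pi}4\Big),\\
F^Y_+(t)&:=\frac1\pi\sum_{0<|\bk|\le Y}c(\bk)\cos\big(2\pi th(\bk)\big).
\end{align*}

\begin{lemma}\label{lem bounded}
For $6\le q<22/3$, the quantities $\|F^Y\|_{B^q}$ and $\|F_+^Y\|_{B^q}$ are bounded uniformly in $Y$.
\end{lemma}

\begin{proof}
Let $f_K$ be the block $K/2<|\bk|\le K$ of either sum. Letting $D\to\infty$ in Theorem \ref{thm mean}, with $s=3$ and with $s=4$, we find that
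\[
\|f_K\|_{B^6}^6\ll K^{-\frac12+\eps},\qquad\|f_K\|_{B^8}^8\ll K^{\frac14+\eps}.
\]
By H\"older's inequality,
\[
\|f_K\|_{B^q}^q\ll K^{-\frac12\cdot\frac{8-q}2+\frac14\cdot\frac{q-6}2+\eps}=K^{\frac{3q-22}8+\eps}.
\]
The exponent is negative for small $\eps$, so the sum of $\|f_K\|_{B^q}$ over $K=1,2,4,\dots$ converges.
\end{proof}

\begin{lemma}\label{lem approx}
We have $\|F-F^Y\|_{B^7}\to0$ as $Y\to\infty$.
\end{lemma}

\begin{proof}
Fix $Y$, let $T\ge2$, and take $\delta=1/T$. As $T\to\infty$, the finite sums $\sum_{K\le Y}F_{\delta,K}(t\pm\delta)$ tend to $F^Y(t)$ uniformly in $t$. Lemma \ref{lem sandwich} therefore gives
\[
|F(t)-F^Y(t)|\le\max_\pm\Big|\sum_{K>Y}F_{\delta,K}(t\pm\delta)\Big|+o(1),
\]
uniformly for $t\in[T,2T]$. Since $(1+K/T)^{-2}T^{-1}\le K^{-1}$, the bound \eqref{eq block} with $s=1$ and $\eps=1/2$ gives $\|F_{\delta,K}\|_{2,3T}\ll K^{-1/4}$. Hence
\[
\limsup_{T\to\infty}\frac1T\int_T^{2T}|F-F^Y|^2\ll Y^{-1/2}.
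\]
Summing over dyadic ranges of $t$, we get $\|F-F^Y\|_{B^2}\ll Y^{-1/4}$.

Now fix $q\in(7,22/3)$. By Corollary \ref{cor Lp} and Lemma \ref{lem bounded}, $\|F-F^Y\|_{B^q}$ is bounded uniformly in $Y$. H\"older's inequality between the exponents $2$ and $q$ finishes the proof.
\end{proof}

Let $1\le j\le7$. We have
\[
F^Y(t)=\frac1{2\pi}\sum_{\sigma=\pm1}\ \sum_{0<|\bk|\le Y}c(\bk)\,e\Big(\sigma\big(th(\bk)+\bk\cdot\bal-\tfrac38\big)\Big).
\]
Expanding the $j$-th power shows that the mean value of $(F^Y)^j$ is the partial sum of \eqref{def Mj} over $|\bk_1|,\dots,|\bk_j|\le Y$. In the same way, the mean value of $(F_+^Y)^j$ is this partial sum with every cosine replaced by $1$. The latter is bounded in $Y$ by Lemma \ref{lem bounded}. Thus \eqref{def Mj} converges absolutely, and the mean value of $(F^Y)^j$ tends to $M_j(\bal)$.

Finally, the inequality $|x^j-y^j|\le j|x-y|(|x|+|y|)^{j-1}$ and H\"older's inequality give
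\[
\|F^j-(F^Y)^j\|_{B^1}\le j\,\|F-F^Y\|_{B^7}\big(\|F\|_{B^7}+\|F^Y\|_{B^7}\big)^{j-1}.
\]
The right side tends to $0$ as $Y\to\infty$, by Corollary \ref{cor Lp} and Lemmas \ref{lem bounded} and \ref{lem approx}. So the limit in \eqref{eq mean Phi} for $\Phi(x)=x^j$ equals $M_j(\bal)$. This proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{Ble} P. M. Bleher, \emph{On the distribution of the number of lattice points inside a family of convex ovals}, Duke Math. J. \textbf{67} (1992), 461--481.

\bibitem{CGZZ} X. Cen, X. Gao, C. Zhang and J. Zhang, \emph{A new bound for the Gauss circle problem}, arXiv:2610.21730.

\bibitem{CGG} L. Colzani, B. Gariboldi and G. Gigante, \emph{$L^p$ norms of the lattice point discrepancy}, arXiv:1805.06520.

\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

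\bibitem{HB92} D. R. Heath-Brown, \emph{The distribution and moments of the error term in the Dirichlet divisor problem}, Acta Arith. \textbf{60} (1992), 389--415.

\bibitem{HB95} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{Her} C. S. Herz, \emph{Fourier transforms related to convex sets}, Ann. of Math. (2) \textbf{75} (1962), 81--92.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Hua} J.-J. Huang, \emph{The density of rational points near hypersurfaces}, Duke Math. J. \textbf{169} (2020), 2045--2077.

\bibitem{Hux95} M. N. Huxley, \emph{The mean lattice point discrepancy}, Proc. Edinburgh Math. Soc. \textbf{38} (1995), 523--531.

\bibitem{Hux03} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. (3) \textbf{87} (2003), 591--609.

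\bibitem{Hux14} M. N. Huxley, \emph{A fourth power discrepancy mean}, Monatsh. Math. \textbf{173} (2014), 231--238.

\bibitem{ISS} A. Iosevich, E. T. Sawyer and A. Seeger, \emph{Mean lattice point discrepancy bounds, II: Convex domains in the plane}, J. Anal. Math. \textbf{101} (2007), 25--63.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: Recent developments in a very classic topic}, arXiv:math/0410522.

\bibitem{Mon} H. L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, CBMS Regional Conference Series \textbf{84}, Amer. Math. Soc., 1994.

\bibitem{Now} W. G. Nowak, \emph{On the average order of the lattice rest of a convex planar domain}, Math. Proc. Cambridge Philos. Soc. \textbf{98} (1985), 1--4.

\bibitem{RS} O. Robert and P. Sargos, \emph{Three-dimensional exponential sums with monomials}, J. Reine Angew. Math. \textbf{591} (2006), 1--20.

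\bibitem{SY} D. Schindler and S. Yamagishi, \emph{Density of rational points near/on compact manifolds with certain curvature conditions}, Adv. Math. \textbf{403} (2022), 108358.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sog} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, Cambridge University Press, 1993.

\bibitem{Sri} R. Srivastava, \emph{Counting rational points in non-isotropic neighborhoods of manifolds}, Adv. Math. \textbf{478} (2025), 110394.

\bibitem{Tsa} K.-M. Tsang, \emph{Higher-power moments of $\Delta(x)$, $E(t)$ and $P(x)$}, Proc. London Math. Soc. (3) \textbf{65} (1992), 65--84.

\end{thebibliography}

\end{document}
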